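\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calT}{\mathcal{T}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sY}{{\sf Y}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tF}{\widetilde F}
\newcommand{\ep}{\epsilon}
\newcommand{\Teich}{Teichm\"uller }
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Dirichlet domains in Teichm\"uller space are finite-sided}
\author{Claude}
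\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the \Teich geodesic segments that remain shortest paths in moduli
space. We prove that the short markings at the two ends of such a segment are
uniformly close, and we give two applications: 1) Every Dirichlet domain for
the mapping class group has finitely many sides, and their number is bounded
independently of the center. 2) On a Siegel set, the distance in moduli space
is exactly the minimum of finitely many \Teich distances. The main theorem is
not a coarse statement. It fails for segments that are shortest up to an
arbitrarily small error.
\end{abstract}

\maketitle

\section{Introduction}

A pair of points in moduli space is joined by many \Teich geodesics, one for
each way of lifting the pair to \Teich space. We would like to know which of
them can be the shortest. Throughout, $S$ is an oriented surface of genus $g$
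with $p$ punctures and complexity $\xi(S)=3g-3+p\geq 1$, and $\Gamma$ is a
subgroup of finite index in the mapping class group $\MCG(S)$. We call a
geodesic segment $[x,y]$ in $\calT(S)$ \emph{$\Gamma$--minimal} if
$$
d_\calT(x,y)\leq d_\calT(x,\gamma y)\qquad\text{for every }\gamma\in\Gamma .
$$
Such a segment can be arbitrarily long and can go arbitrarily deep into the
thin part. Our main theorem says that it nevertheless makes only bounded
progress in the marking graph $\calM(S)$.

\begin{Thm}\label{Thm:Main}
There is a constant $C=C(S,\Gamma)$ so that, if $[x,y]$ is $\Gamma$--minimal
and $\mu$ and $\nu$ are short markings at $x$ and $y$, then
$d_\calM(\mu,\nu)\leq C$.
\end{Thm}

The proof is built on Rafi's description of a \Teich geodesic \cite{Raf14}. A
subsurface $Y$ makes progress only during an interval of time in which it is
isolated. In that interval one can cap off its boundary and obtain a geodesic
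in $\calT(Y)$. Rafi uses this to get estimates with bounded error. We use the
fact that the capped surface contains an \emph{exact} copy of the flat
structure on $Y$. If $Y$ makes a lot of progress, then the capped geodesic has
a shortcut in the moduli space of $Y$. We show that this shortcut can be
transplanted to $S$ with no increase at all in dilatation. Teichm\"uller's
uniqueness theorem then shows that the original segment was not minimal.

Our first application concerns the \emph{Dirichlet domain}
$$
\calD_x=\big\{y\in\calT(S) : d_\calT(y,x)\leq d_\calT(y,\gamma x)
\text{ for every }\gamma\in\Gamma\big\}.
$$
McCarthy and Papadopoulos \cite{MP96} introduced these domains as analogues of
the Dirichlet polyhedra of hyperbolic geometry. The basic finiteness property
of the classical polyhedra is that, for a lattice, they have finitely many
sides. To our knowledge, whether this holds for $\MCG(S)$ has remained open for
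every surface with $\xi(S)\geq 2$. We show that it does, with a bound that is
uniform in the center.

\begin{Thm}\label{Thm:Dirichlet}
There is a constant $N=N(S,\Gamma)$ so that, for every $x\in\calT(S)$, the set
$\Sigma_x=\{\gamma\in\Gamma:\calD_x\cap\gamma\calD_x\neq\emptyset\}$ has at
most $N$ elements, and
$$
\calD_x=\big\{y\in\calT(S) : d_\calT(y,x)\leq d_\calT(y,\gamma x)
\text{ for every }\gamma\in\Sigma_x\big\}.
$$
Moreover, every accumulation point of $\calD_x$ in Thurston's boundary is a
weighted multicurve contained in one of at most $N$ pants decompositions.
\end{Thm}

Our second application is to reduction theory. For a marking $\mu$, let
$\Omega_\mu$ be the set of points at which $\mu$ is short. A \emph{Siegel set}
is a finite union of sets $\Omega_\mu$. Large Siegel sets map onto
$\calT(S)/\Gamma$, and are rough fundamental domains of the kind constructed by
Keen \cite{Kee77}. Using Minsky's product regions theorem \cite{Min96a},
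Leuzinger \cite{Leu10} described the metric on moduli space up to
quasi-isometry, and Farb and Masur \cite{FM10b} described it up to an additive
error. We obtain a formula with no error.

\begin{Thm}\label{Thm:Siegel}
For every Siegel set $\Omega$ there is a finite set $\Phi\subset\Gamma$ so
that, for all $x,y\in\Omega$,
$$
d_{\calT/\Gamma}(x,y)=\min_{\gamma\in\Phi}d_\calT(x,\gamma y).
$$
Also, the number of shortest geodesics between two points of $\calT(S)/\Gamma$
is bounded in terms of $S$ and $\Gamma$.
\end{Thm}

The closest earlier result is the theorem of Farb and Masur \cite{FM10a} that a
ray in moduli space is eventually distance minimizing if and only if it is a
Strebel ray. Theorem~\ref{Thm:Main} is a uniform version, for finite segments,
of the ``only if'' part (see Remark~\ref{Rem:Rays}), and we share with them the
strategy of looking for a shortcut. Their theorem treats one infinite ray at a
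time. It does not exclude infinitely many sides of $\calD_x$ escaping into the
thin part.

Estimates with an additive error cannot exclude this either.

\begin{Thm}\label{Thm:Sharp}
For all $\eta>0$ and $C>0$ there are points $x,y\in\calT(S)$ with
$d_\calT(x,y)\leq d_\calT(x,\gamma y)+\eta$ for every $\gamma\in\MCG(S)$, whose
short markings are more than $C$ apart.
\end{Thm}

\subsection*{Organization of the paper}
Section~\ref{Sec:Background} states the results we quote. In
Section~\ref{Sec:Twist} we compute the twisting along a geodesic with an error
that stays bounded however short the curve is. In Section~\ref{Sec:Shortcut} we
construct two kinds of shortcuts, one in a flat cylinder and one in an isolated
subsurface. Theorem~\ref{Thm:Main} is proven in Section~\ref{Sec:Minimal}, and
the other three theorems in Section~\ref{Sec:Applications}. One step is a
compactness argument, so the constants $C$ and $N$ are not effective.

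\subsection*{Notation}
We write $A\lesssim B$ if $A/B$ is bounded above by a constant depending only
on $S$. We write $A\asymp B$ if $A\lesssim B\lesssim A$, and $A=O(B)$ if
$|A|\lesssim B$. The \emph{oscillation} of a function on a set is the diameter
of its image.

\section{Markings and geodesics}\label{Sec:Background}

In this section we fix our terminology and recall the coarse description of a
\Teich geodesic.

\subsection*{\Teich maps}
A nonzero integrable holomorphic quadratic differential $q$ on $x$ defines a
singular flat metric. Applying the matrix $\operatorname{diag}(e^t,e^{-t})$ in
its natural coordinates gives a differential $q_t$ on a surface $x_t$, and
$t\mapsto x_t$ is a unit speed geodesic. The resulting affine map $x_a\to x_b$
is the \emph{\Teich map}. It has dilatation $e^{2(b-a)}$ and takes flat
geodesics to flat geodesics. We use these maps to identify the surfaces $x_t$.
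By Teichm\"uller's theorem, each homotopy class of homeomorphisms contains a
unique map of least dilatation, and the dilatation of that map is constant.

\subsection*{Markings}
A \emph{marking} consists of a pants decomposition, called the base, and a
transversal for each base curve $\alpha$. The transversal meets $\alpha$
minimally and meets no other base curve. Markings are the vertices of a
connected locally finite graph $\calM(S)$, on which $\MCG(S)$ acts properly
with finitely many orbits \cite{MM00}.

A \emph{domain} is an essential connected subsurface $Y$ that is not a pair of
pants. We allow $Y=S$, and we give annuli complexity zero. As usual,
$d_Y(\mu,\nu)$ is the distance between the projections of $\mu$ and $\nu$ to
the curve graph $\calC(Y)$. For an annulus with core $\alpha$ we write
$d_\alpha$. In that case one projects the transversal of $\alpha$ if $\alpha$
is a base curve, and the base curves crossing $\alpha$ otherwise.

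\begin{theorem}[{Masur--Minsky \cite[Theorem 6.12]{MM00}}]\label{Thm:MM}
For every $B$ there is a $C$ so that, if $d_Y(\mu,\nu)\leq B$ for every domain
$Y$, then $d_\calM(\mu,\nu)\leq C$.
\end{theorem}

A marking is \emph{short} at $x$ if the following hold in the hyperbolic metric
of $x$.
\begin{itemize}
\item Each base curve is homotopic to a loop of length at most $L_0$ in the
$\ep_0$--thick part of $x$.
\item The transversal of a base curve $\alpha$ is homotopic to a loop made of
at most two \emph{radial arcs} and at most two arcs of length at most $L_0$ in
the $\ep_0$--thick part. A radial arc is a geodesic arc that crosses the
standard collar of $\alpha$ orthogonally to $\alpha$.
\end{itemize}
We fix $L_0$ and $\ep_0$, depending only on $S$, so that every point has a
short marking. This is possible by Bers' theorem, because pairs of pants with
bounded cuffs form a compact family once their collars and cusps are removed.

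If $Y$ is not an annulus, the projection of a short marking to $\calC(Y)$ is
independent of the choice up to $O(1)$, so we may write $d_Y(x,y)$. We call the
projection of $x\in\calT(S)$ to $\calC(S)$ its \emph{shadow}. The shadow map is
coarsely Lipschitz and takes geodesics to uniform unparametrized
quasi-geodesics \cite{MM99}.

\subsection*{Thick geodesics}
A point of \Teich space is $\ep$--\emph{thick} if it has no closed geodesic of
length less than $\ep$. A segment is $\ep$--thick if all of its points are. For
each marking $\mu$, choose a point $x_\mu$ in a fixed thick part at which the
curves of $\mu$ have bounded length.

\begin{theorem}[{Rafi \cite{Raf05}; see \cite[Theorem 5.5, Remark 5.8]{Raf14}}]
\label{Thm:Thick}
For every $B$ there is an $\ep>0$ so that, if $d_Z(\mu,\nu)\leq B$ for every
proper domain $Z$, then $[x_\mu,x_\nu]$ is $\ep$--thick.
\end{theorem}

The next statement is a standard form of Minsky's contraction and stability
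theorems \cite{Min96b}; see also \cite[Proposition 2.9]{ACT15}.

\begin{theorem}[Minsky]\label{Thm:Contract}
For every $\ep>0$ there is a $B'$ with the following property. Let $\sigma$ be
an $\ep$--thick segment, let $u,v\in\calT(S)$, and let $\bar u,\bar v$ be
points of $\sigma$ nearest to $u,v$. If $d_\calT(\bar u,\bar v)\geq B'$, then
$[u,v]$ passes within $B'$ of every point of $[\bar u,\bar v]$.
\end{theorem}

\subsection*{Isolated subsurfaces}
Let $Y$ be a proper domain that is not an annulus. When we write $\calT(Y)$, we
regard the boundary components of $Y$ as punctures. Let $\sY$ be the
representative of $Y$ with flat geodesic boundary that avoids the interiors of
the cylinders about $\partial Y$. It is the same subset for every $q_t$, and
its area does not depend on $t$. Fix $M_0$ large enough for the next theorem,
and so large that the core of any annulus of modulus $M_0$ is a base curve of
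every short marking.

\begin{theorem}[{Rafi \cite[Theorems 4.2 and 5.3]{Raf14}}]\label{Thm:Isolated}
There is an interval $I_Y\subset\RR$, possibly empty, and a \Teich geodesic
$(y_t,p_t)$ in $\calT(Y)$ defined for $t\in I_Y$, so that:
\begin{enumerate}
\item If $[a,b]$ is disjoint from $I_Y$, then $d_Y(x_a,x_b)=O(1)$.
\item For $t\in I_Y$, each boundary component of $Y$ is the core of an annulus
in $\sY$ that has modulus at least $M_0$ in $x_t$.
\item For $t\in I_Y$, the flat surface $p_t$ is obtained from $(\sY,q_t)$ by
attaching a once-punctured flat disk, called a \emph{cap}, to each boundary
component. The \Teich maps of the two geodesics agree on $\sY$.
\item For $t\in I_Y$, the shadow of $y_t$ is within $O(1)$ of the projection of
$x_t$ to $\calC(Y)$.
\end{enumerate}
\end{theorem}

Item (3) is the construction in the proof of \cite[Theorem 4.2]{Raf14}. A cap
may be degenerate, but we only make use of the interior of $\sY$.

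\section{Twisting along a \Teich geodesic}\label{Sec:Twist}

Fix a curve $\alpha$ and a geodesic $(x_t,q_t)$. The flat geodesics homotopic
to $\alpha$ fill a cylinder $F$, possibly of height zero. Suppose the height is
positive, and fix an arc across $F$. Rotate and rescale $(F,q_t)$ so that its
core has holonomy $1$, and let $\tau_t$, with $\im\tau_t>0$, be the holonomy of
the arc. In these coordinates the \Teich map $x_a\to x_b$ is the real linear
map that fixes $1$ and sends $\tau_a$ to $\tau_b$. If the height is zero, we
set $\re\tau_t=0$.

\begin{theorem}\label{Thm:Twist}
If $\mu_a$ and $\mu_b$ are short markings at $x_a$ and $x_b$, then
$$
d_\alpha(\mu_a,\mu_b)=|\re\tau_b-\re\tau_a|+O(1).
$$
\end{theorem}

The flat and hyperbolic notions of twisting about $\alpha$ are known to agree
up to an error of the order of the reciprocal of the hyperbolic length of
$\alpha$ \cite[Theorem 4.3]{Raf07}. This suffices for estimating distances up
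to a constant, but it would allow infinitely many Dehn twists to contribute
sides to $\calD_x$. We need the error to be bounded.

\subsection*{A flat angular coordinate}
Fix $(x,q)$. Let $\tX$ be the completion of the universal cover of $x$ in the
flat metric. It is a CAT(0) space, with a cone point of infinite angle for each
lift of a puncture. Let $A$ be a deck transformation representing $\alpha$, and
let $\ell$ be its translation length. The axes of $A$ fill a flat strip $\tF$,
possibly a single line, which is a lift of $F$. Define $s\colon\tX\to\RR$ by
projecting to the nearest point of $\tF$, taking the coordinate along the axes,
and dividing by $\ell$. Then $s$ is $(1/\ell)$--Lipschitz and $s\circ A=s+1$.

\begin{lemma}\label{Lem:GB}
Let $\sigma$ be an embedded path in $\tX$ that is disjoint from $\tF$. Suppose
that $\sigma$ is a geodesic (and set $\kappa=0$), or that it is smooth and
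nonsingular with total absolute curvature $\kappa$. Then the oscillation of $s$
on $\sigma$ is at most $3+\kappa$. Consequently:
\begin{enumerate}
\item The increments of $s$ along a geodesic $\gamma$ and along
$\gamma\cap\tF$ differ by at most $6$.
\item The oscillation of $s$ on any other lift of $F$ is at most $7$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the oscillation exceeds an integer $n\geq1$. Choose a subarc of
$\sigma$ along which $s$ increases by more than $n$ and attains its extreme
values only at the endpoints. Join the endpoints to their projections, which
lie on one boundary line $b$ of $\tF$. Together with a segment of $b$, these
three paths bound a disk.

The cone points inside the disk have angle at least $2\pi$. The interior angles
are at least $\pi/2$ at the two projections, and at least $\pi$ at the other
points of $b$ and along the two perpendiculars. Over one period of $b$, the
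total excess of these angles over $\pi$ is a multiple of $\pi$, because the
linear holonomy of $A$ is $\pm1$. This excess is not zero, since otherwise
$\tF$ could be widened. The two remaining corners have exterior angle at most
$\pi$ each. So the Gauss--Bonnet formula gives $2\pi\leq3\pi+\kappa-n\pi$. This
proves the first assertion.

Since $\tF$ is convex, (1) follows. Two distinct lifts of $F$ can meet only
along their boundaries. They meet in a segment of length at most $\ell$, since
otherwise generators of their stabilizers would agree on a segment and hence be
equal. Lifts of $F$ are convex, so (2) follows from (1).
\end{proof}

\subsection*{Small disks}
Next we show that $s$ is nearly constant on sets that are small in the
conformal sense.

\begin{lemma}\label{Lem:Disk}
There is an $M_1=M_1(S)$ with the following property. Let $D\subset D'$ be
closed disks in $\tX$ so that $D'$ projects injectively to the punctured
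surface $x$ and $D'\smallsetminus D$ has modulus at least $M_1$. Let $z\in D$,
and let $r$ be the flat distance from $z$ to $\partial D'$. Then $D$ lies in
the flat ball $B(z,r/10)$. Furthermore:
\begin{enumerate}
\item The oscillation of $s$ on $D$ is at most $3$.
\item If $z$ lies in some lift of $F$, then $r\leq\ell$.
\item If $q$ has no zero in $D'$, then a natural coordinate of $q$ is injective
on $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
A flat ball of radius $R$ in $x$ has area $O(R^2)$. Indeed, each of its points
is the end of a straight segment of length at most $R$ that starts at the
center, at a zero or at a puncture, and the total angle at these points is
bounded.

Suppose that $D$ is not contained in $B(z,r/10)$, and let $c$ be a loop in
$D'\smallsetminus D$ that surrounds $D$. A geodesic between two points of $D$
can be extended in both directions until it meets $c$. Hence $c$ has diameter
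at least $r/10$. Also, $c$ crosses the shortest path from $z$ to $\partial D'$.
So $c$ has length at least $r/10$ inside $D'\cap B(z,2r)$, a set of area
$O(r^2)$. By the length--area inequality, $D'\smallsetminus D$ has modulus
$O(1)$. We take $M_1$ larger than this bound.

If $B(z,r/10)$ misses $\tF$, then (1) follows from Lemma~\ref{Lem:GB}, because
balls are convex. If it contains a point $w\in\tF$, then $Aw\notin D'$, so
$\ell\geq 9r/10$. In this case (1) holds because $s$ is $(1/\ell)$--Lipschitz.
In (2), a conjugate of $A$ moves $z$ a distance $\ell$ and out of $D'$. In (3),
the ball $B(z,r)$ is a Euclidean disk.
\end{proof}

In particular, $s$ has bounded oscillation on every lift of an arc of bounded
hyperbolic length that lies in a fixed thick part of $x$. A radial arc can be
very long, so it needs a separate argument.

\begin{lemma}\label{Lem:Radial}
Suppose that $\alpha$ has hyperbolic length at most $L_0$. Then $s$ has
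oscillation $O(1)$ on every lift of a radial arc in the collar of $\alpha$.
\end{lemma}

\begin{proof}
Write the collar as $\{|\im\zeta|<m\}/\ZZ$, so that radial arcs are vertical,
and write $q=\varphi(\zeta)\,d\zeta^2$. By Lemma~\ref{Lem:Disk}(1), $s$ has
bounded oscillation on any subarc of bounded $\zeta$--length. (Such a subarc
near an end of the collar lies in a fixed thick part.) So we may discard $O(1)$
subarcs of bounded $\zeta$--length. The collar is embedded, so it contains
$O(1)$ zeros of $q$. It is therefore enough to treat an annulus
$a<\im\zeta<b$ with no zeros. Let $d=d(\zeta)$ be the distance from $\im\zeta$
to $\{a,b\}$.

Where $d\geq1$, apply Lemma~\ref{Lem:Disk} to the disks $D'$ and $D$ about
$\zeta$ of radius $1/3$ and of a fixed smaller radius. The natural coordinate
$w=\int\sqrt\varphi\,d\zeta$ is injective on $D$. Koebe's theorems give
\begin{equation}\label{Eq:Koebe}
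|\varphi'/\varphi|\lesssim1\qquad\text{and}\qquad
|\varphi(\zeta)|^{1/2}\lesssim r,
\end{equation}
where $r$ is as in that lemma. The function $\varphi'/\varphi$ is periodic, and
its mean is $2\pi ik$ for an integer $k$. Expanding it in a Fourier series and
integrating, we find that for $d\geq2$
\begin{equation}\label{Eq:Monomial}
\varphi(\zeta)=c\,e^{2\pi ik\zeta}\,e^{h(\zeta)},\qquad
|h|+|h'|\lesssim e^{-2\pi d},
\end{equation}
where $c$ is a constant and $h$ is periodic.

Suppose that $k\neq0$. Along a vertical line, the variation of $\arg\varphi$
is that of $\im h$. So the vertical line has total absolute curvature $O(1)$ in
the flat metric. The horizontal circle through $\zeta$ is homotopic to
$\alpha$, so $\ell\lesssim|\varphi(\zeta)|^{1/2}$. If $\zeta$ lies in $F$, then
$|\varphi(\zeta)|^{1/2}\lesssim\ell$ by \eqref{Eq:Koebe} and
Lemma~\ref{Lem:Disk}(2). Since $|\varphi|\asymp|c|\,e^{-2\pi k\im\zeta}$, the
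heights of such points lie in an interval of bounded length, which we discard.
At most two subarcs remain. Their lifts miss $\tF$, and Lemma~\ref{Lem:GB}
applies.

Suppose that $k=0$. Then $\sqrt\varphi$ is periodic. Let $\omega$ be its mean.
By \eqref{Eq:Monomial}, the function $w/\omega-\zeta$ is periodic with
derivative $O(e^{-2\pi d})$. Hence there is a $d_0=O(1)$ so that, for
$d\geq d_0$, the map $w/\omega$ is injective and is within $1/10$ of a
translation. It follows that the region $d\geq d_0+1$ is contained in a flat
cylinder with core $\alpha$, and hence in $F$. On the lift of this region to
$\tF$, the function $s$ equals $\pm\re(w/\omega)$ plus a constant, so it has
bounded oscillation on vertical lines. On the other lifts we use
Lemma~\ref{Lem:GB}(2).
\end{proof}

\subsection*{Twisting of a short marking}
Let $\delta$ be a curve that crosses $\alpha$. Choose a deck transformation $G$
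representing $\delta$ and an axis $\gamma$ of $G$ that crosses $\tF$. Orient
$\gamma$ from the right side of $\tF$ to the left, and let $\tw_q(\delta)$ be
the increment of $s$ along $\gamma\cap\tF$.

By Lemma~\ref{Lem:GB}, $s$ is constant up to $O(1)$ on each of the two ends of
$\gamma\smallsetminus\tF$. So, if $\gamma'$ is an axis for a second curve
$\delta'$, the number of integers $j$ for which $A^j\gamma'$ links $\gamma$ is
$|\tw_q(\delta)-\tw_q(\delta')|+O(1)$. That is,
\begin{equation}\label{Eq:Link}
d_\alpha(\delta,\delta')=|\tw_q(\delta)-\tw_q(\delta')|+O(1).
\end{equation}

\begin{proposition}\label{Prop:Twist}
Let $\mu$ be short at $x$. Let $\delta$ be the transversal of $\alpha$ if
$\alpha$ is a base curve of $\mu$, and a base curve crossing $\alpha$
otherwise. Then $\tw_q(\delta)=O(1)$ for every $q$ on $x$.
\end{proposition}

\begin{proof}
Take the representative of $\delta$ given by the definition of a short marking.
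Its $G$--invariant lift meets $\tF$ at some point $z$. One period of this lift
consists of $O(1)$ arcs to which Lemma~\ref{Lem:Disk} or Lemma~\ref{Lem:Radial}
applies. Hence $s(G^{\pm1}z)=s(z)+O(1)$. By Lemma~\ref{Lem:GB}(2), we have
$s=s(z)+O(1)$ on all of $G\tF$ and $G^{-1}\tF$.

Write $\gamma\cap\tF=[e,e']$, ordered in the direction in which $G$ translates.
The segment $[G^{-1}e,Ge']$ contains $[e,e']$, and its endpoints lie in
$G^{-1}\tF$ and $G\tF$. So the increment of $s$ along it is $O(1)$. Now apply
Lemma~\ref{Lem:GB}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Twist}]
Choose $\delta_a$ in $\mu_a$ and $\delta_b$ in $\mu_b$ as in
Proposition~\ref{Prop:Twist}. Equation~\eqref{Eq:Link} for $q_b$, and the
proposition at times $b$ and $a$, give
$$
d_\alpha(\mu_a,\mu_b)=|\tw_{q_b}(\delta_a)|+O(1)
=|\tw_{q_b}(\delta_a)-\tw_{q_a}(\delta_a)|+O(1).
$$
The segment $\gamma\cap\tF$ for $\delta_a$ does not depend on $t$. If $F$ has
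positive height, its holonomy at time $t$ is $\tau_t$ plus a real constant. So
the last difference is $\re\tau_b-\re\tau_a$. If $F$ has height zero, the
difference is at most $1$, because the number of full periods in the segment
does not depend on $t$.
\end{proof}

\section{Shortcuts}\label{Sec:Shortcut}

A $\Gamma$--minimal segment is also minimal for any subgroup of $\Gamma$. So,
in this section and the next, we assume that $\Gamma$ is normal in $\MCG(S)$.
Minimality is then preserved by $\MCG(S)$. By the triangle inequality, it also
passes to subsegments. We disprove minimality with the following criterion.

\begin{lemma}\label{Lem:Criterion}
Let $f\colon x\to y$ be the \Teich map, with dilatation $K$, and let $\phi$ be
a homeomorphism of $x$ representing an element of $\Gamma$. Suppose that
$f\circ\phi$ is homotopic to a $K$--quasiconformal map whose dilatation is less
than $K$ on a set of positive area. Then $[x,y]$ is not $\Gamma$--minimal.
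\end{lemma}

\begin{proof}
By Teichm\"uller's theorem, the least dilatation in the class of $f\circ\phi$
is less than $K$. It equals $e^{2d_\calT(x,\gamma y)}$ for some
$\gamma\in\Gamma$.
\end{proof}

\subsection*{Shortcuts in a cylinder}

\begin{lemma}\label{Lem:Cylinder}
Let $n$ be the index of $\Gamma$. If $[x_a,x_b]$ is $\Gamma$--minimal, then
$|\re\tau_b-\re\tau_a|\leq n/2$ for every curve $\alpha$.
\end{lemma}

\begin{proof}
The real linear map that fixes $1$ and sends $\tau$ to $\tau'$ has dilatation
$K$, where
$$
K+\frac1K=2+\frac{|\tau-\tau'|^2}{\im\tau\,\im\tau'}.
$$
Suppose that $|\re\tau_b-\re\tau_a|>n/2$. Then, for one choice of sign, the map
sending $\tau_a$ to $\tau_b\pm n$ has smaller dilatation than the \Teich map.
The two maps agree on both boundary circles of $F$. They differ by the $n$--th
power of a Dehn twist, which lies in $\Gamma$. Use the new map on $F$ and the
\Teich map elsewhere, and apply Lemma~\ref{Lem:Criterion}.
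\end{proof}

\subsection*{Matching a shortcut at the punctures}
To transplant a shortcut from a capped surface to $S$, we need it to agree with
the \Teich map on the caps. No loss in dilatation is allowed, so we cannot
simply interpolate between the two maps. Instead we use the classical fact that
an affine stretch of a round disk extends conformally to the exterior of the
disk. This is in the spirit of Strebel's frame mappings \cite{Str76}.

\begin{lemma}\label{Lem:Frame}
Let $f\colon y\to y'$ be a \Teich map of punctured surfaces, with differential
$p$ and dilatation $e^{2L}$. Let $P$ be a set of punctures, and let $\phi$ be a
diffeomorphism of $y$ that is the identity near $P$. Suppose that $f\circ\phi$
is homotopic to a map of dilatation less than $e^{2L}$. Then there are disjoint
smooth closed disks $D_i$ about the points of $P$, and a quasiconformal map
$g\colon y\to y'$, so that:
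\begin{enumerate}
\item $\phi$ is the identity on $D_i$, and $p$ has no zero in
$D_i\smallsetminus P$.
\item $g=f$ on $\bigcup D_i$, and $g$ is homotopic to $f\circ\phi$ relative to
$\bigcup D_i$.
\item Outside $\bigcup D_i$, the dilatation of $g$ is at most some
$K'<e^{2L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a map $g_0$, homotopic to $f\circ\phi$, that has dilatation less
than $e^{2L}$ and is conformal near $P$. Start with the given map of smaller
dilatation, and replace its Beltrami coefficient by zero on a small
neighborhood of $P$. As the neighborhood shrinks, the target of the resulting
map converges to $y'$ in \Teich space. The universal curve has local smooth
trivializations that are fiberwise conformal near the punctures. So we can
return to $y'$ by a map that is conformal near $P$ and has dilatation close to
$1$. The composition is $g_0$.

Now consider a point of $P$, where $p$ has cone angle $k\pi$ with $k\geq1$.
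Choose local coordinates $z$ on $y$ and $z'$ on $y'$ so that the natural
coordinates are $w=z^{k/2}$ and $w'=(z')^{k/2}$, and so that
$$
f(w)=w\cosh L+\bar w\sinh L.
$$
For small $r>0$ let $D_i=\{|w|\leq r\}$. Outside $D_i$ define
$$
J(w)=w\cosh L+\frac{r^2}{w}\sinh L.
$$
This map is injective and conformal on $|w|\geq r$. It is odd, so it is well
defined on the cone. It agrees with $f$ on $\partial D_i$, where
$\bar w=r^2/w$.

In the coordinates $\zeta=\log z$ and $\zeta'=\log z'$ we have
$$
J(\zeta)=\zeta+\frac2k\log\big(\cosh L+r^2e^{-k\zeta}\sinh L\big),\qquad
g_0(\zeta)=\zeta+c+\psi(e^\zeta),
$$
where $\psi$ is holomorphic and $\psi(0)=0$. We use the principal branch of the
logarithm for $J$, and the matching lift of $f$. We choose the lift of $g_0$,
and hence the constant $c$, by lifting the homotopy from $f\circ\phi$ to $g_0$.
This choice does not depend on $r$.

Take $R$ large, and then take $r$ much smaller than $e^{-kR}$. On the annulus
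$-2R\leq\re\zeta\leq-R$, both $J$ and $g_0$ are $C^1$--close to fixed
translations. On this annulus use $(1-\chi)J+\chi g_0$, where $\chi$ is a
function of $\re\zeta$ that increases from $0$ to $1$ with $|\chi'|\leq2/R$.
The derivative of this map is as close to the identity as we like.

Define $g$ to be $f$ on $D_i$, then $J$, then the interpolation, and finally
$g_0$ on the rest of $y$. This is a proper local homeomorphism of degree one,
so it is a homeomorphism. It satisfies (1) and (3). By the choice of $c$,
corresponding lifts of $g$ and $f\circ\phi$ to the universal cover agree over
$\bigcup D_i$. This gives (2).
\end{proof}

\subsection*{Shortcuts in an isolated subsurface}

\begin{proposition}\label{Prop:Shortcut}
For every $\ep>0$ there is a $T=T(S,\Gamma,\ep)$ with the following property.
Let $Y$ be a proper domain that is not an annulus. Suppose that
$[-T,T]\subset I_Y$ and that $y_t$ is $\ep$--thick for every $t\in[-T,T]$. Then
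$[x_{-T},x_T]$ is not $\Gamma$--minimal.
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence of $\Gamma$--minimal segments that
satisfy the hypotheses with $T=T_n\to\infty$. After passing to a subsequence
and applying mapping classes, we may assume that $Y$ does not depend on $n$.
Let $P$ be the set of punctures of $Y$ that come from $\partial Y$.

Consider the diffeomorphisms of $Y$ that are the identity near $P$ and whose
extensions to $S$ by the identity lie in $\Gamma$. They represent a subgroup
$\Gamma_Y$ of finite index in the mapping class group of the punctured surface
$Y$. The $\ep$--thick part of $\calT(Y)/\Gamma_Y$ is compact. Fix $L$ larger
than its diameter.

Let $(y^n,p^n)$ be the $n$--th capped surface at time $0$. Rescale the flat
metrics so that $p^n$ has area one. After applying mapping classes supported in
$Y$ and passing to a subsequence, $(y^n,p^n)$ converges to some $(y,p)$. Let
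$$
f_n\colon y^n\to(y^n)'\qquad\text{and}\qquad f\colon y\to y'
$$
be the \Teich maps obtained by flowing $p^n$ and $p$ for time $L$. There are
diffeomorphisms $h_n\colon y\to y^n$ and $h'_n\colon y'\to(y^n)'$, compatible
with the markings, whose dilatations tend to $1$ and under which the
differentials converge. Then $(h'_n)^{-1}f_nh_n\to f$ uniformly on the surface
with its punctures filled in. The convergence is smooth away from the zeros and
punctures, since the maps are affine in natural coordinates.

\emph{The caps shrink to the punctures.} Let $\alpha$ be a boundary component
of $Y$, with flat length $\ell_t(\alpha)$ at time $t$. At the times $\pm T_n$
it is the core of an annulus of modulus at least $M_0$ and area at most one.
Hence $\ell_{\pm T_n}(\alpha)^2\leq1/M_0$. The horizontal length of $\alpha$
scales by $e^t$ and its vertical length by $e^{-t}$. Therefore
$$
\ell_0(\alpha)\leq e^{-T_n}\big(\ell_{T_n}(\alpha)+\ell_{-T_n}(\alpha)\big)
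\longrightarrow0 .
$$
So each cap of $p^n$ is a once-punctured disk whose boundary has length tending
to zero. Since $p^n\to p$, the preimages of the caps under $h_n$ converge to
the points of $P$.

\emph{The limit has a shortcut.} Both $y$ and $y'$ are $\ep$--thick, so their
distance in $\calT(Y)/\Gamma_Y$ is less than $L$. Thus there is a
diffeomorphism $\phi$ of $y$ that is the identity near $P$, whose extension to
$S$ lies in $\Gamma$, and for which $f\circ\phi$ is homotopic to a map of
dilatation less than $e^{2L}$. Let $D_i$, $g$ and $K'$ be given by
Lemma~\ref{Lem:Frame}, and let $U$ be the closure of
$y\smallsetminus\bigcup D_i$. For large $n$ the caps lie in the interiors of
the disks $h_n(D_i)$. So $h_n(U)$ lies in the interior of $\sY$, and we can
regard it as a subsurface of $x_0$ that is isotopic to $Y$. By
Theorem~\ref{Thm:Isolated}(3), the \Teich map $x_0\to x_L$ equals $f_n$ on this
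subsurface.

\emph{The shortcut can be transplanted.} The maps $(h'_n)^{-1}f_nh_nf^{-1}$
converge to the identity in $C^1$ near the circles $f(\partial D_i)$. Cut them
off to obtain diffeomorphisms of $y'$ that converge to the identity in $C^1$,
and precompose $h'_n$ with these. The dilatation of $h'_n$ still tends to $1$,
and now
$$
h'_n\circ f=f_n\circ h_n\qquad\text{on }\partial U.
$$
Define $g_n\colon x_0\to x_L$ to be $h'_n\circ g\circ h_n^{-1}$ on $h_n(U)$,
and to be the \Teich map elsewhere. The two definitions agree on
$h_n(\partial U)$, because $g=f$ on $\partial U$. The dilatation of $g_n$ is
exactly $e^{2L}$ outside $h_n(U)$. On $h_n(U)$ it is at most $K'(1+o(1))$,
which is less than $e^{2L}$ for large $n$.

The maps $(h'_n)^{-1}f_nh_n$ and $f$ agree on $\partial U$ and are uniformly
close on $U$, so they are homotopic relative to $\partial U$. Together with
Lemma~\ref{Lem:Frame}(2), this shows that $g_n$ is homotopic to the \Teich map
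precomposed with the extension of $h_n\phi h_n^{-1}$ by the identity. That
extension lies in $\Gamma$. By Lemma~\ref{Lem:Criterion}, $[x_0,x_L]$ is not
$\Gamma$--minimal. For $T_n\geq L$ this is a contradiction.
\end{proof}

\section{Minimal segments}\label{Sec:Minimal}

To apply Proposition~\ref{Prop:Shortcut}, we need a long thick subsegment of
the capped geodesic. The endpoints of that geodesic may be very thin, so
Theorem~\ref{Thm:Thick} does not apply to it directly.

\begin{lemma}\label{Lem:Middle}
For every $B$ there is an $\ep>0$ so that for every $T$ there is a $D$ with the
following property. Let $Y$ be a domain that is not an annulus. Let $\mu$ and
$\nu$ be markings of $Y$ with $d_Y(\mu,\nu)\geq D$ and with
$d_Z(\mu,\nu)\leq B$ for every proper domain $Z$ of $Y$. If $u,v\in\calT(Y)$
satisfy $d_Y(u,\mu)\leq B$ and $d_Y(v,\nu)\leq B$, then $[u,v]$ contains an
$\ep$--thick subsegment of length $2T$.
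\end{lemma}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $S$ and $B$. By
Theorem~\ref{Thm:Thick}, the segment $\sigma=[x_\mu,x_\nu]$ in $\calT(Y)$ is
$\ep'$--thick, where $\ep'$ depends only on $S$ and $B$. Let $B'$ be given by
Theorem~\ref{Thm:Contract}, and let $\bar u$ and $\bar v$ be points of $\sigma$
nearest to $u$ and $v$.

Either $d_\calT(x_\mu,\bar u)<B'$, or $[x_\mu,u]$ passes within $B'$ of
$\bar u$. The shadow of $[x_\mu,u]$ is an unparametrized quasi-geodesic with
close endpoints, so it has bounded diameter. In both cases $d_Y(\mu,\bar u)$ is
bounded. Similarly, $d_Y(\nu,\bar v)$ is bounded. The shadow map is coarsely
Lipschitz, so $d_\calT(\bar u,\bar v)$ is as large as we like when $D$ is
large.

Choose points along $[\bar u,\bar v]$, including its endpoints, at spacing at
most $1$. By Theorem~\ref{Thm:Contract}, each is within $B'$ of a point of
$[u,v]$. Consecutive points obtained in this way are at most $2B'+1$ apart. So
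they span a subsegment of $[u,v]$ that lies within $3B'+1$ of $\sigma$ and has
length at least $d_\calT(\bar u,\bar v)-2B'$. This subsegment is $\ep$--thick
for some $\ep$ depending only on $\ep'$ and $B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
We prove by induction on $k$ that there is a constant $B_k=B_k(S,\Gamma)$ with
the following property. If $[x_a,x_b]$ is $\Gamma$--minimal and $\mu_a$ and
$\mu_b$ are short markings at its endpoints, then
$$
d_Y(\mu_a,\mu_b)\leq B_k\qquad\text{for every domain $Y$ with }\xi(Y)\leq k.
$$
The theorem follows from the case $k=\xi(S)$ and Theorem~\ref{Thm:MM}. For
$k=0$ the domains are annuli, and the bound follows from
Theorem~\ref{Thm:Twist} and Lemma~\ref{Lem:Cylinder}.

Let $0<k<\xi(S)$, and let $Y$ be a domain of complexity $k$ for which
$d_Y(\mu_a,\mu_b)$ is large. By Theorem~\ref{Thm:Isolated}(1) and the coarse
continuity of projections, there is an interval $[c,d]\subset I_Y\cap[a,b]$
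with
$$
d_Y(x_c,x_d)\geq d_Y(\mu_a,\mu_b)-O(1).
$$
By the choice of $M_0$, short markings at $x_c$ and $x_d$ contain $\partial Y$
in their bases. So they restrict to markings $\mu$ and $\nu$ of $Y$. The
subsegment $[x_c,x_d]$ is $\Gamma$--minimal. Hence, by induction,
$d_Z(\mu,\nu)\leq B_{k-1}$ for every proper domain $Z$ of $Y$. By
Theorem~\ref{Thm:Isolated}(4), $d_Y(y_c,\mu)$ and $d_Y(y_d,\nu)$ are $O(1)$.

Now choose $\ep$ from Lemma~\ref{Lem:Middle}, with $B=B_{k-1}+O(1)$. Then
choose $T$ from Proposition~\ref{Prop:Shortcut}, and then $D$ from
Lemma~\ref{Lem:Middle}. If $d_Y(\mu,\nu)\geq D$, then $[y_c,y_d]$ has an
$\ep$--thick subsegment of length $2T$. By the proposition, the corresponding
subsegment of $[x_a,x_b]$ is not $\Gamma$--minimal, which is impossible. So
$d_Y(\mu_a,\mu_b)\leq D+O(1)$.

Finally, let $k=\xi(S)$, so that the only new domain is $S$. Apply
Lemma~\ref{Lem:Middle} to $[x_a,x_b]$ itself, with $2T$ larger than the
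diameter of the $\ep$--thick part of $\calT(S)/\Gamma$. An $\ep$--thick segment
of length $2T$ is not $\Gamma$--minimal. Hence $d_S(\mu_a,\mu_b)<D$.
\end{proof}

\section{Dirichlet domains}\label{Sec:Applications}

We return to an arbitrary subgroup $\Gamma$ of finite index, and let $C$ be the
constant of Theorem~\ref{Thm:Main}. The action of $\MCG(S)$ on $\calM(S)$ is
proper and cocompact. So there is an $N$ that bounds both the number of
markings in a ball of radius $2C$ and, for any markings $\mu$ and $\nu$, the
number of mapping classes $\gamma$ with $d_\calM(\mu,\gamma\nu)\leq2C$.

\begin{proof}[Proof of Theorem~\ref{Thm:Dirichlet}]
Let $\mu$ be short at $x$. A point $y$ lies in $\calD_x$ exactly when $[x,y]$
is $\Gamma$--minimal. Suppose that $y\in\calD_x\cap\gamma\calD_x$, and let
$\nu$ be short at $y$. Both $[x,y]$ and $[\gamma x,y]$ are $\Gamma$--minimal,
and $\gamma\mu$ is short at $\gamma x$. Hence
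$$
d_\calM(\mu,\gamma\mu)\leq d_\calM(\mu,\nu)+d_\calM(\nu,\gamma\mu)\leq2C.
$$
This shows that $|\Sigma_x|\leq N$.

Next let $y\notin\calD_x$. We must find $\gamma\in\Sigma_x$ with
$d_\calT(y,\gamma x)<d_\calT(y,x)$. Let $z$ be the last point of $[x,y]$ in the
closed set $\calD_x$, and let $z_n\in(z,y]$ converge to $z$. Choose
$\gamma_n\in\Gamma$ with $z_n\in\gamma_n\calD_x$. Since $z_n\notin\calD_x$, we
have $d_\calT(z_n,\gamma_nx)<d_\calT(z_n,x)$. By proper discontinuity we may
assume that $\gamma_n=\gamma$ is constant. Then
$z\in\calD_x\cap\gamma\calD_x$, so $\gamma\in\Sigma_x$, and
$$
d_\calT(y,\gamma x)\leq d_\calT(y,z_n)+d_\calT(z_n,\gamma x)
<d_\calT(y,z_n)+d_\calT(z_n,x)=d_\calT(y,x).
$$

Finally, suppose that $y_n\in\calD_x$ converges to a projective measured
lamination $[\lambda]$. The short markings at the points $y_n$ are among the at
most $N$ markings within $C$ of $\mu$. After passing to a subsequence, one of
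these markings is short at every $y_n$. Its base curves have bounded length, so
they have zero intersection number with $\lambda$. Hence $\lambda$ is a
weighted multicurve contained in that base.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Siegel}]
Write $\Omega=\Omega_{\mu_1}\cup\dots\cup\Omega_{\mu_m}$. Let $\Phi$ be the
finite set of $\gamma\in\Gamma$ with $d_\calM(\mu_i,\gamma\mu_j)\leq C$ for
some $i$ and $j$. Let $x,y\in\Omega$. If $\gamma$ minimizes
$d_\calT(x,\gamma y)$, then $[x,\gamma y]$ is $\Gamma$--minimal, so
$\gamma\in\Phi$ by Theorem~\ref{Thm:Main}.

For arbitrary $x$ and $y$, with short markings $\mu$ and $\nu$, every shortest
geodesic in $\calT(S)/\Gamma$ between their images lifts to a $\Gamma$--minimal
segment $[x,\gamma y]$. Then $d_\calM(\mu,\gamma\nu)\leq C$, and there are at
most $N$ such $\gamma$.
\end{proof}

\begin{remark}\label{Rem:Rays}
Suppose that every initial segment of a ray $(x_t,q_t)$ is $\Gamma$--minimal.
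By Theorem~\ref{Thm:Main}, a single marking is short at a sequence of times
tending to infinity. Its base curves have bounded extremal length, and hence
bounded flat length, at these times. So they have zero horizontal length, and
the vertical foliation is a weighted multicurve. This recovers the fact that
distance minimizing rays are Strebel \cite{FM10a}.
\end{remark}

We finish by showing that Theorem~\ref{Thm:Main} has no approximate version.

\begin{proof}[Proof of Theorem~\ref{Thm:Sharp}]
Fix $x_0\in\calT(S)$, and let $\alpha$ be a curve of least extremal length in
$x_0$. Let $x_t$ be the Strebel ray along which
$\Ext_{x_t}(\alpha)=e^{-2t}\Ext_{x_0}(\alpha)$. For every $\gamma\in\MCG(S)$ we
have $\Ext_{\gamma x_0}(\alpha)\geq\Ext_{x_0}(\alpha)$, and therefore
$d_\calT(\gamma x_0,x_t)\geq t$. So $[x_0,x_t]$ is minimal, and by
Theorem~\ref{Thm:Main} the short markings along the ray form a finite set.

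Let $x$ be the image of $x_0$ under a power of the Dehn twist about $\alpha$.
If the power is large, the short markings at $x$ are more than $C$ away from
this finite set. By \cite[Lemma 3.3]{FBR18} and its proof, the horoball
$\{z:\Ext_z(\alpha)<\Ext_{x_0}(\alpha)\}$ is the increasing union of the open
balls of radius $t$ about the points $x_t$. Since
$\Ext_x(\alpha)=\Ext_{x_0}(\alpha)$, the point $x$ lies in the closure of this
horoball. Hence $d_\calT(x,x_t)<t+\eta$ for large $t$, while
$d_\calT(x,\gamma x_t)\geq t$ for every $\gamma$. Take $y=x_t$.
\end{proof}

\end{document}
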